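\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\Br{\mathop{\mathrm{Br}}\nolimits}
\def\Pic{\mathop{\mathrm{Pic}}\nolimits}
\def\Spec{\mathop{\mathrm{Spec}}\nolimits}
\def\CH{\mathop{\mathrm{CH}}\nolimits}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\tN{\widetilde{N}}

\begin{document}
\title{The strong coniveau of unirational varieties with trivial Brauer group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth projective unirational varieties over $\C$ whose third integral cohomology group is torsion free and contains classes that are not of strong coniveau one.
\end{abstract}
\maketitle

\setcounter{section}{-1}
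\section{Introduction}
Let $Y$ be a smooth projective variety over $\C$, and put $H^i(Y)=H^i(Y,\Z)$. We write $N^1H^3(Y)$ for the group of classes in $H^3(Y)$ that vanish on some dense Zariski open set. We write $\tN^1H^3(Y)$ for the subgroup generated by the Gysin images $f_*H^1(D)$, where $f:D\to Y$ is a morphism from a smooth projective variety of dimension $\dim Y-1$. Elements of these two groups are said to have coniveau one and strong coniveau one, respectively. The quotient
\begin{equation}\label{eq:inv}
N^1H^3(Y)/\tN^1H^3(Y)
\end{equation}
is finite. O.~Benoist and J.~C.~Ottem~\cite{BO} proved that it is a stable birational invariant. Using Steenrod operations, they gave the first examples in which it is not zero. N.~Yagita~\cite{Ya} studied it for approximations of classifying spaces by means of Milnor operations.

When $Y$ is rationally connected we have $N^1H^3(Y)=H^3(Y)$~\cite{BS,CTV}, and there are two obstructions to stable rationality attached to this group. One is \eqref{eq:inv}. The other is the torsion subgroup of $H^3(Y)$, used by M.~Artin and D.~Mumford~\cite{AM}, which is isomorphic to the Brauer group $\Br(Y)$.

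C.~Voisin~\cite{Vo} proved that $H^3(Y)$ has strong coniveau one modulo torsion for every rationally connected threefold, and Z.~Tian~\cite{Ti} extended this to torsion classes. In higher dimension J.~C.~Ottem and J.~V.~Rennemo~\cite{OR} found Fano varieties for which \eqref{eq:inv} is not zero. They have $H^3=\Z/2$, so their irrationality is already seen by the Brauer group. As far as we know, two questions have remained open. Does Voisin's theorem, taken modulo torsion, hold in all dimensions? Can \eqref{eq:inv} be non-zero for a rationally connected variety whose Artin--Mumford invariant vanishes?

We answer the first question negatively and the second affirmatively. The obstruction is the Milnor operation $Q_1$, which is recalled in 1.0.

\begin{theorem}\label{thm:main}
For every prime $p$ there is a smooth projective unirational variety $Y$ over $\C$ such that
\begin{enumerate}
\item $H^3(Y)$ is torsion free, that is, $\Br(Y)=0$;
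\item $Q_1\bar\sigma\neq 0$ in $H^{2p+2}(Y,\F_p)$ for some $\sigma\in H^3(Y)$.
\end{enumerate}
In particular $N^1H^3(Y)/\tN^1H^3(Y)$ has a quotient of order $p$.
\end{theorem}

It follows that $Y$ is not homotopy equivalent to any stably rational smooth projective variety. It also follows that all Abel--Jacobi maps of families of codimension two cycles on $Y$ lift to one fixed cover of degree $p$ of the intermediate Jacobian (3.4).

Section 2 gives, for each $p$, a torsion class on a unirational variety that is not killed by $Q_1$. Section 3 shows that this class is pulled back from a unirational variety with no torsion in $H^3$. For this we form a family over $\PP^1$ in which the class lives over a disc and dies near its boundary, and we extend it by zero.

The dimension of $Y$ is large. For the first question alone we give an example of dimension nine in 3.5. We do not determine the least possible dimension in either question.

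\subsection{Conventions.}
Varieties are over $\C$ unless another field is named. A bar over a cohomology class means reduction modulo $p$, and $\beta$ is the Bockstein operation on $H^*(-,\F_p)$. We fix a primitive $p$-th root of unity $\zeta$ and use it to identify $\mu_p$ with $\F_p$.

We put $\Br(X)=H^2_{\text{\'et}}(X,\mathbb{G}_m)$, and refer to~\cite{CTS} for the following facts. If $X$ is regular and integral, then $\Br(X)$ injects into the Brauer group of the function field. For a smooth variety in characteristic zero, its image consists of the classes with zero residue along every prime divisor. On a smooth projective variety every Brauer class is the class of a Severi--Brauer scheme $P\to X$ (Gabber), and it pulls back to zero on $P$.

The exponential sequence gives a natural map $\delta:\Br(X)\to H^3(X)$. On the Brauer class of $u\in H^2(X,\F_p)$ it is the integral Bockstein of $u$. If $X$ is smooth, projective and rationally connected, for instance unirational, then $X$ is simply connected, $\Pic(X)=H^2(X)$ is free, and $\delta$ is an isomorphism onto the torsion of $H^3(X)$.

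\section{Preliminaries}
\setcounter{subsection}{-1}
\subsection{The Milnor operation $Q_1$}
The operation $Q_1=P^1\beta-\beta P^1$, where $P^1=Sq^2$ if $p=2$, is a stable graded derivation of degree $2p-1$. It kills the Thom class of a complex vector bundle, because the universal Thom space has no cohomology in odd degrees. So it commutes with the Gysin maps of morphisms between smooth projective varieties. By resolution of singularities it kills the classes of algebraic cycles.

Every element of $H^1(D)$ is pulled back from the circle, so $Q_1$ kills its reduction. If $S$ is smooth, projective and connected, then $Q_1$ also kills the reduction of every element of $H_1(S)=H^{2\dim S-1}(S)$, for reasons of degree. This gives the following obstruction, which is that of \cite{BO}; see also \cite{Ya}.

\begin{prop}\label{prop:Q}
Let $Y$ be smooth and projective, and let $\sigma\in H^3(Y)$. Then $Q_1\bar\sigma=0$ in each of the following cases.
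\begin{enumerate}
\item $\sigma\in\tN^1H^3(Y)$.
\item $\sigma=[\mathcal Z]_*\gamma$, where $S$ is smooth, projective and connected, $\mathcal Z\in\CH^2(S\times Y)$ and $\gamma\in H_1(S)$.
\end{enumerate}
\end{prop}

We will also use that a birational morphism $\mu$ of smooth projective varieties induces an injection $\mu^*$ on $H^*(-,\F_p)$, since $\mu_*\mu^*=1$.

\subsection{Brauer groups of fibrations}
Let $\pi:F\to B$ be a flat projective morphism of smooth varieties over a field of characteristic zero. Assume that the geometric generic fibre $\overline F$ is a product of projective spaces, and that the fibres over the points of codimension one are geometrically integral.

Let $\kappa$ be the function field of $B$. The Galois group of $\kappa$ permutes the extremal generators of the nef cone of $\overline F$, and these form a basis of $\Pic(\overline F)$. Hence $H^1(\kappa,\Pic(\overline F))=0$. Since $\Br(\overline F)=0$, the Hochschild--Serre spectral sequence shows that any $\gamma\in\Br(F)$ agrees generically with $\pi^*b$ for some $b\in\Br(\kappa)$.

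Let $z\in B$ have codimension one, and let $z'$ be the generic point of its fibre. The ramification index is one, so the residue of $\pi^*b$ at $z'$ is the restriction of the residue of $b$ at $z$. The former is zero. The restriction map
$H^1(\kappa(z),\Q/\Z)\to H^1(\kappa(z'),\Q/\Z)$
is injective, because $\kappa(z)$ is algebraically closed in $\kappa(z')$. Thus $b\in\Br(B)$, and we obtain the following standard fact.

\begin{prop}\label{prop:surj}
Under these assumptions $\pi^*:\Br(B)\to\Br(F)$ is surjective.
\end{prop}

\subsection{$\Br(X_K)$}
Let $X$ be smooth, projective and unirational, and let $K=\C(t)$. The group $\Br(X)$ is finite. Choose an integer $e\geq2$ that annihilates it, and a cyclic extension $L/K$ of degree $e$. Let $B$ be the form of $X^e_K$ obtained by letting $\mathrm{Gal}(L/K)$ permute the factors cyclically. The diagonal descends to a morphism $\Delta:X_K\to B$.

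As $H^1(X)=0$ and $H^2(X)$ is free, the K\"unneth formula gives $H^3(X^e)=\bigoplus_i p_i^*H^3(X)$. In characteristic zero the Brauer group of a smooth projective variety does not change under an extension of algebraically closed fields. Therefore
\[
\Br(B_{\overline K})=\bigoplus_{i=1}^e p_i^*\Br(X),
\]
and the Galois group of $K$ acts by permuting the summands transitively. So the image of $b\in\Br(B)$ in this group is $\sum_i p_i^*b_0$ for some $b_0\in\Br(X)$. The image of $\Delta^*b$ in $\Br(X_{\overline K})$ is then $eb_0=0$.

On the other hand $\Br(X_K)\to\Br(X_{\overline K})$ is injective. Indeed $\Br(K)=0$ by Tsen's theorem, and $H^1(K,\Pic(X_{\overline K}))=0$ because $\Pic(X_{\overline K})=\Pic(X)$ is a lattice with trivial action. We have shown the following.

\begin{prop}\label{prop:diag}
The map $\Delta^*:\Br(B)\to\Br(X_K)$ is zero.
\end{prop}

\section{$\Br(X_p)$ and $H^3(X_p)$}
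We construct a unirational variety $X_p$ with a Brauer class detected by $Q_1$. Removing ramification with the help of Severi--Brauer varieties is a classical device \cite{AM,Sa,CTO}, and testing it on subgroups of rank two is due to F.~Bogomolov~\cite{Bog}. The point here is to do so without losing any cohomology in degrees up to $2p+2$.

\subsection{Computation of residues}
Let $V=\F_p^4$, and let $x_1,x_2\in H^1(V,\F_p)$ be the first two coordinates. Put
\[
\omega(g,h)=x_1(g)x_2(h)-x_2(g)x_1(h).
\]
Let $g\in V$ act on $\PP^{p-1}$ by the matrix $M_1^{x_1(g)}M_2^{x_2(g)}$, where $M_1=\mathrm{diag}(1,\zeta,\dots,\zeta^{p-1})$ and $M_2$ is the cyclic shift. The matrices of $g$ and $h$ commute up to the factor $\zeta^{\pm\omega(g,h)}$. So if $\omega(g,h)\neq0$, then $g$ has exactly $p$ fixed points, and $h$ permutes them cyclically.

Let $\mathcal A$ be the set of subgroups $A\subset V$ of order $p^2$ on which $\omega$ is not zero. For $A\in\mathcal A$ put
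\[
Z_A=\{\varphi:V\to\PP^{p-1}\mid \varphi(a+v)=a\cdot\varphi(v)\ \text{for all } a\in A,\ v\in V\},
\]
with the action $(g\varphi)(v)=\varphi(v+g)$. This is a product of $p^2$ copies of $\PP^{p-1}$ indexed by $V/A$. The group $V$ acts faithfully on it and permutes the factors transitively. Evaluation at $0$ is an $A$-equivariant morphism $Z_A\to\PP^{p-1}$.

Set $Z=\prod_{A\in\mathcal A}Z_A$ and $K_0=\C(Z)^V$, and let $X_p$ be a smooth projective model of $K_0$. It is unirational. Through the Galois extension $\C(Z)/K_0$, the characters $x_i$ give classes $a_i\in K_0^*/K_0^{*p}$. The cup product $x_1x_2$ gives the symbol
\[
\alpha=(a_1,a_2)\in\Br(K_0).
\]

Take a prime divisor of $X_p$, and an extension $w$ of its valuation to $\C(Z)$. Let $V_w\subset V$ be the decomposition group, and write the completion of $K_0$ as $\kappa((\varpi))$. The corresponding element of $H^1(\kappa((\varpi)),V)$ has the form $(\varpi)\otimes g+\rho$. Here $g$ generates the inertia group, and $\rho$ is a homomorphism from the Galois group of $\kappa$ to $V_w$. Since $(\varpi)\cup(\varpi)=0$, the residue of $\alpha$ is, up to sign, the character $\omega(g,\rho(-))$.

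Suppose that this character is not zero. Then $\omega(g,h)\neq0$ for some $h\in V_w$, and $A=\langle g,h\rangle$ belongs to $\mathcal A$. The centre of $w$ on $Z$ is an irreducible subvariety that is fixed pointwise by $g$ and is stable under $h$. Its image under $Z\to Z_A\to\PP^{p-1}$ is therefore a single fixed point of $g$, and this point is also fixed by $h$. No such point exists. So all residues vanish, which gives the following.

\begin{prop}\label{prop:unr}
The class $\alpha$ lies in $\Br(X_p)$. At the generic point it is split by $K_0(\sqrt[p]{a_1})$.
\end{prop}

\subsection{}
We next show that low degree classes of $V$ survive in the equivariant cohomology of $Z$. The argument is that of the localization theorem~\cite{Qu}. Consider the spectral sequence
\[
E_2^{i,j}=H^i(V,H^j(Z,\F_p))\Longrightarrow H^{i+j}_V(Z,\F_p).
\]
The cohomology of $Z$ has a basis of monomials in the hyperplane classes of the factors, and $V$ permutes this basis. An invariant monomial other than $1$ involves all $p^2$ factors of some $Z_A$. Its degree is then at least $2p^2>2p+1$. Hence for $0<j\leq 2p+1$ the row $E_2^{*,j}$ is a direct sum of modules $H^*(V',\F_p)$, with $V'$ a proper subgroup of $V$.

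Let $\Theta$ be the product of the classes $\beta x$ over all non-zero $x\in H^1(V,\F_p)$. It restricts to zero on every proper subgroup, so it annihilates these rows on every page. It is not a zero divisor in $H^*(V,\F_p)$, since that ring is free over the polynomial ring generated by the Bocksteins of a basis of $H^1(V,\F_p)$.

The differentials are linear over $H^*(V,\F_p)$. By induction on $r$, for $2\leq r\leq 2p+2$ we have $E_r^{*,0}=H^*(V,\F_p)$, and $d_r:E_r^{*,r-1}\to E_r^{*,0}$ is zero. No later differential can reach $E^{i,0}$ with $i\leq 2p+2$. This proves the following.

\begin{prop}\label{prop:inj}
The map $H^i(V,\F_p)\to H^i_V(Z,\F_p)$ is injective for $i\leq 2p+2$.
\end{prop}

\subsection{$H^3(X_p)$}
By the construction of Godeaux and Serre~\cite{Se}, there are a representation $W$ of $V$ and a smooth complete intersection $S\subset\PP(W)$ of dimension $2p+3$ on which $V$ acts freely. The variety $T=(Z\times S)/V$ is smooth and projective. In degrees at most $2p+2$ the maps
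\[
H^*(V,\F_p)\to H^*_V(Z,\F_p)\to H^*_V(Z\times\PP(W),\F_p)\to H^*(T,\F_p)
\]
are injective. This follows from Proposition~\ref{prop:inj}, the projective bundle formula and the Lefschetz hyperplane theorem, respectively.

The projection to $Z$ induces a dominant rational map $T\dashrightarrow X_p$. Resolve it by a birational morphism $T'\to T$ with $T'$ smooth and projective. On $T'$, the pullback of $\alpha$ and the Brauer class of $x_1x_2$ agree at the generic point, so they are equal. Thus $\overline{\delta\alpha}$ and $\beta(x_1x_2)$ have the same image in $H^3(T',\F_p)$.

Write $y_i=\beta x_i$. From $Q_1x_i=y_i^p$ and $Q_1y_i=0$ we get
\[
Q_1\beta(x_1x_2)=Q_1(y_1x_2-x_1y_2)=y_1y_2^p-y_1^py_2 .
\]
This is a non-zero element of $H^{2p+2}(V,\F_p)$, so it is non-zero on $T$ and on $T'$. We conclude as follows.

\begin{prop}\label{prop:X}
We have $Q_1(\overline{\delta\alpha})\neq0$ in $H^{2p+2}(X_p,\F_p)$.
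\end{prop}

\section{$H^3(Y)$}
In 3.1--3.3 we let $X$ be any smooth projective unirational variety, with function field $K_0$ and generic point $\eta$. We let $\alpha\in\Br(X)$ be a class that is split at $\eta$ by the \'etale algebra $K_0[u]/(u^n-a)$, for some $a\in K_0^*$ and $n\geq2$. Let $P\to X$ be a Severi--Brauer scheme with class $\alpha$, and let $e\geq 2$ annihilate $\Br(X)$.

\subsection{}
Let $t$ be a coordinate on $\PP^1$ and put $K=\C(t)$. Consider the smooth projective cyclic covers of $\PP^1$
\[
C_1:\ u^n=\frac{t}{t-1},\qquad C_2:\ v^e=t-3 .
\]
The first is branched over $0$ and $1$, and the second over $3$ and $\infty$. So $C=C_1\times_{\PP^1}C_2$ is a smooth connected Galois cover with group $\Gamma=\Z/n\times\Z/e$.

Let $P^{(n)}$ be the $n$-fold fibre product of $P$ over $X$, and put $M=(P^{(n)})^e$. The group $\Z/n$ acts on each $P^{(n)}$ by cyclic permutation, and $\Z/e$ permutes the $e$ copies of $P^{(n)}$ cyclically. These actions commute. We obtain morphisms
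\[
\mathcal Y=(C\times M)/\Gamma\longrightarrow\mathcal B=(C_2\times X^e)/(\Z/e)\longrightarrow\PP^1 .
\]
The variety $\mathcal Y$ is smooth over $\PP^1\smallsetminus\{0,1,3,\infty\}$. Let $Y_1\to\mathcal Y$ be a projective resolution that is an isomorphism over this open set.

The variety $Y_1$ is unirational. To see this, take a dominant morphism $X'\to X$ from a smooth projective rational variety. Since $\Br(X')=0$, the pullback of $P$ is birational over $X'$ to $X'\times\PP^m$ for some $m$. So $M$ is equivariantly dominated by $(X'\times(\PP^m)^n)^e$, which is equivariantly birational to a permutation representation $W'$ of $\Gamma$. Finally $(C\times W')/\Gamma$ is generically a vector bundle over $\PP^1$, so it is rational.

Now cover $\PP^1(\C)$ by the two discs
\[
\mathbb D=\{|t|<2\},\qquad \mathbb D'=\{|t|>1\}\cup\{\infty\}.
\]
A subscript will denote the part of a space lying over an open set. The cover $C_2$ is trivial over $\mathbb D$. Choosing a sheet identifies $\mathcal B_{\mathbb D}$ with $\mathbb D\times X^e$. Projection to the first copy of $X$ then defines a holomorphic map
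\[
\phi:(Y_1)_{\mathbb D}\longrightarrow\mathcal B_{\mathbb D}\longrightarrow X .
\]
On the annulus $\mathbb D\cap\mathbb D'$ the function $t/(t-1)$ has a holomorphic $n$-th root, so $C_1$ is trivial there as well. Hence
\[
(Y_1)_{\mathbb D\cap\mathbb D'}\cong(\mathbb D\cap\mathbb D')\times M,
\]
and on this set $\phi$ factors through $P\to X$. As $\alpha$ pulls back to zero on $P$, the class $\phi^*\delta\alpha$ vanishes over the annulus. The Mayer--Vietoris sequence
\[
H^3(Y_1)\to H^3((Y_1)_{\mathbb D})\oplus H^3((Y_1)_{\mathbb D'})\to H^3((Y_1)_{\mathbb D\cap\mathbb D'})
\]
provides a class $\sigma_1\in H^3(Y_1)$ with
\begin{equation}\label{eq:glue}
\sigma_1|_{(Y_1)_{\mathbb D}}=\phi^*\delta\alpha,\qquad \sigma_1|_{(Y_1)_{\mathbb D'}}=0 .
\end{equation}

\subsection{}
We now map $X$ rationally into the fibre of $Y_1$ over $t=0$.

Let $F$ and $B$ be the generic fibres of $Y_1$ and $\mathcal B$ over $K$. Then $B$ is the variety of 1.2, with $L=\C(C_2)$. The morphism $\pi:F\to B$ is smooth, and its geometric fibres are products of projective spaces.

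The diagonal of $X^e$ gives a morphism $\PP^1\times X\to\mathcal B$, whose generic fibre is $\Delta:X_K\to B$. Likewise the diagonal $P^{(n)}\subset M$ gives a subvariety $F_0\subset F$ lying over $\Delta(X_K)$. It is the twist of $P^{(n)}_K$ by $K'=\C(C_1)$, that is, the Weil restriction of $P_{K'}$ along $X_{K'}\to X_K$. So for a field $\Phi\supset K$ and a point $x\in X(\Phi)$, the $\Phi$-points of $F_0$ over $x$ are the points of the fibre $P_x$ with values in $\Phi\otimes_KK'$.

Take $R=K_0[[s]]$ and $\Phi=K_0((s))$, and embed $K$ in $\Phi$ by
\[
t\longmapsto t(s)=\frac{as^n}{as^n-1}\in sR .
\]
Then $t/(t-1)$ maps to $as^n$, so that $\Phi\otimes_KK'\cong\Phi[u]/(u^n-a)$. This algebra splits $\alpha$ at $\eta$. Consequently there is a point $y\in F_0(\Phi)$ over $\eta\in X(\Phi)$.

Since $Y_1$ is proper, $y$ extends to a morphism $\Spec R\to Y_1$. Its closed point is a $K_0$-point of $Y_1$, which is a rational map $X\dashrightarrow Y_1$. Choose a birational morphism $\mu:\widetilde X\to X$, with $\widetilde X$ smooth and projective, on which this map becomes a morphism $j_1:\widetilde X\to Y_1$.

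The composite $\Spec R\to\mathcal B$ is the image of the $R$-point $(t(s),\eta)$ of $\PP^1\times X$, because the two agree over $\Phi$. Hence $j_1$ lands in the fibre over $t=0$, and $\phi\circ j_1=\mu$. By \eqref{eq:glue},
\begin{equation}\label{eq:pull}
j_1^*\sigma_1=\mu^*\delta\alpha .
\end{equation}

On the other hand, let $\gamma\in\Br(Y_1)$. By Proposition~\ref{prop:surj}, its restriction to $F$ is $\pi^*b$ for some $b\in\Br(B)$. The point $\pi(y)$ factors through $\Delta$, so $y^*\gamma=0$ in $\Br(\Phi)$ by Proposition~\ref{prop:diag}. The map $\Br(R)\to\Br(\Phi)$ is injective. So $\gamma$ pulls back to zero on $\Spec R$, and then on its closed point $\Spec K_0$. Therefore
\begin{equation}\label{eq:zero}
j_1^*\Br(Y_1)=0 .
\end{equation}

\subsection{}
It remains to remove the torsion. The group $\Br(Y_1)$ is finite. Choose Severi--Brauer schemes $P_1,\dots,P_r$ over $Y_1$ whose classes generate it, and put
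\[
Y=P_1\times_{Y_1}\cdots\times_{Y_1}P_r .
\]
This is a smooth projective variety. The map $\Br(Y_1)\to\Br(Y)$ is surjective by Proposition~\ref{prop:surj}, and it kills the generators. So $\Br(Y)=0$. If $Y'\to Y_1$ is a dominant morphism from a smooth projective rational variety, then each $P_i$ pulls back to a projective bundle over $Y'$. Thus $Y$ is unirational.

By \eqref{eq:zero}, each $j_1^*P_i$ has a point over $K_0$. After replacing $\widetilde X$ by a further birational model, $j_1$ therefore lifts to a morphism $j:\widetilde X\to Y$. Let $\sigma$ be the pullback of $\sigma_1$ to $Y$. With \eqref{eq:pull} we have proved the following.

\begin{theorem}\label{thm:lift}
Let $X$ be a smooth projective unirational variety, and let $\alpha\in\Br(X)$ be split by a cyclic extension of $\C(X)$. Then there are a smooth projective unirational variety $Y$ with $\Br(Y)=0$, a class $\sigma\in H^3(Y)$, a birational morphism $\mu:\widetilde X\to X$ with $\widetilde X$ smooth and projective, and a morphism $j:\widetilde X\to Y$, such that $j^*\sigma=\mu^*\delta\alpha$.
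\end{theorem}

By Proposition~\ref{prop:unr} we can apply this to $X=X_p$ and $\alpha=(a_1,a_2)$. Proposition~\ref{prop:X} and the injectivity of $\mu^*$ give
\[
j^*Q_1\bar\sigma=\mu^*Q_1(\overline{\delta\alpha})\neq0 .
\]
So $\tau\mapsto Q_1\bar\tau$ is a non-zero homomorphism from $H^3(Y)=N^1H^3(Y)$ to an $\F_p$-vector space. It vanishes on $\tN^1H^3(Y)$ by Proposition~\ref{prop:Q}. This completes the proof of Theorem~\ref{thm:main}.

\subsection{}
Let $Y$ be as in Theorem~\ref{thm:main}, and let
\[
J=H^3(Y,\C)/(F^2H^3(Y,\C)+H^3(Y))
\]
be its intermediate Jacobian. Since $H^3(Y)$ is torsion free, $H_1(J)=H^3(Y)$.

\begin{cor}
\begin{enumerate}
\item $Y$ is not homotopy equivalent to a stably rational smooth projective variety.
\item There is an isogeny $J'\to J$ of degree $p$ with the following property. For every smooth connected projective variety $S$, every $s_0\in S$ and every $\mathcal Z\in\CH^2(S\times Y)$, the Abel--Jacobi map
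\[
\psi:S\to J,\qquad s\mapsto \mathrm{AJ}(\mathcal Z_s-\mathcal Z_{s_0})
\]
lifts to $J'$. In particular, if $\psi$ is surjective, then none of its fibres is connected.
\end{enumerate}
\end{cor}
\begin{proof}
(1) For a stably rational variety the group \eqref{eq:inv} is zero~\cite{BO}, and $N^1H^3=H^3$. By Proposition~\ref{prop:Q}, $Q_1$ then kills the reduction of every integral class of degree three. This property depends only on the homotopy type, and $Y$ does not have it.

(2) Choose a subgroup $\Lambda\subset H^3(Y)$ of index $p$ that contains the kernel of $\tau\mapsto Q_1\bar\tau$. Let $J'\to J$ be the cover with $H_1(J')=\Lambda$. The map $\psi$ is holomorphic and induces $[\mathcal Z]_*$ on $H_1$~\cite[Chapter 12]{VoB}. The image of $[\mathcal Z]_*$ lies in $\Lambda$ by Proposition~\ref{prop:Q}, so $\psi$ lifts. If $\psi$ is surjective, then so is its lift, by dimension. Each fibre of $\psi$ is then a disjoint union of $p$ non-empty closed sets.
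\end{proof}

\subsection{}
If we only ask for the failure of Voisin's theorem modulo torsion, the gluing of 3.1 can be carried out on a quadric bundle. Let $p=2$, so that $Q_1\bar\tau=\bar\tau^2$ for an integral class $\tau$ of degree three. Ottem and Rennemo~\cite{OR} construct a smooth Fano sixfold $X$ with a smooth conic bundle $P\to X$, whose class $\sigma_0\in H^3(X)$ satisfies $\bar\sigma_0^2\neq0$.

Let $\mathcal E$ be the rank three bundle of trace zero elements in the associated quaternion algebra. It carries the non-degenerate quadratic form $v\mapsto v^2$. Put $f=t(t-1)(t-3)(t-4)$. Inside the bundle of lines in $\mathcal E\oplus\mathcal O_{\PP^1}(-2)$ over $X\times\PP^1$, define
\[
Y_0:\quad v^2=f(t)\,w^2 .
\]
The roots of $f$ are simple, so $Y_0$ is smooth of dimension nine. It is rationally connected by~\cite{GHS}. Let $q:Y_0\to X$ be the projection. The vertices $v=0$ of the quadric cones over $t=0$ and $t=3$ give two sections $i_0$ and $i_3$ of $q$.

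On the annulus $\mathbb D\cap\mathbb D'$ the function $f$ has a square root. There the equation becomes the vanishing of the reduced norm, and the quadric is $P\times_XP$. So $q^*\sigma_0$ vanishes over the annulus. As in 3.1, we obtain $\sigma\in H^3(Y_0)$ which equals $q^*\sigma_0$ over $\mathbb D$ and $0$ over $\mathbb D'$. Thus $i_0^*\sigma=\sigma_0$ and $i_3^*\sigma=0$.

All fibres of $Y_0\to X\times\PP^1$ are geometrically integral, and $\Br(X\times\PP^1)=\Br(X)$. By Proposition~\ref{prop:surj}, every torsion class $\tau\in H^3(Y_0)$ comes from $X$, so that $i_0^*\tau=i_3^*\tau$. (Zero-cycles on quadric fibrations that, like $i_0-i_3$, are invisible to the Brauer group were studied by R.~Parimala and V.~Suresh~\cite{PS}.) We get
\[
(i_0^*-i_3^*)\,Q_1(\bar\sigma+\bar\tau)=\bar\sigma_0^2\neq0
\]
for every torsion class $\tau$. Proposition~\ref{prop:Q} now gives our last statement.

\begin{prop}
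There is a smooth projective rationally connected variety $Y_0$ of dimension nine such that
\[
H^3(Y_0)\neq\tN^1H^3(Y_0)+H^3(Y_0)_{\mathrm{tors}} .
\]
\end{prop}

\begin{thebibliography}{99}
\bibitem{AM} M.~Artin and D.~Mumford, \emph{Some elementary examples of unirational varieties which are not rational}, Proc. London Math. Soc. 25 (1972).
\bibitem{BO} O.~Benoist and J.~C.~Ottem, \emph{Two coniveau filtrations}, Duke Math. J. 170 (2021).
\bibitem{BS} S.~Bloch and V.~Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983).
\bibitem{Bog} F.~A.~Bogomolov, \emph{The Brauer group of quotient spaces by linear group actions}, Math. USSR Izv. 30 (1988).
\bibitem{CTO} J.-L.~Colliot-Th\'el\`ene and M.~Ojanguren, \emph{Vari\'et\'es unirationnelles non rationnelles: au-del\`a de l'exemple d'Artin et Mumford}, Invent. Math. 97 (1989).
\bibitem{CTS} J.-L.~Colliot-Th\'el\`ene and A.~N.~Skorobogatov, \emph{The Brauer--Grothendieck group}, Springer, 2021.
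\bibitem{CTV} J.-L.~Colliot-Th\'el\`ene and C.~Voisin, \emph{Cohomologie non ramifi\'ee et conjecture de Hodge enti\`ere}, Duke Math. J. 161 (2012).
\bibitem{GHS} T.~Graber, J.~Harris and J.~Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003).
\bibitem{OR} J.~C.~Ottem and J.~V.~Rennemo, \emph{Fano varieties with torsion in the third cohomology group}, J. Reine Angew. Math. (2024).
\bibitem{PS} R.~Parimala and V.~Suresh, \emph{Zero-cycles on quadric fibrations: finiteness theorems and the cycle map}, Invent. Math. 122 (1995).
\bibitem{Qu} D.~Quillen, \emph{The spectrum of an equivariant cohomology ring I}, Ann. of Math. 94 (1971).
\bibitem{Sa} D.~J.~Saltman, \emph{Noether's problem over an algebraically closed field}, Invent. Math. 77 (1984).
\bibitem{Se} J.-P.~Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium internacional de topolog\'ia algebraica, Mexico City, 1958.
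\bibitem{Ti} Z.~Tian, \emph{Local-global principle and integral Tate conjecture for certain varieties}, preprint, 2022.
\bibitem{VoB} C.~Voisin, \emph{Hodge theory and complex algebraic geometry I}, Cambridge University Press, 2002.
\bibitem{Vo} C.~Voisin, \emph{On the coniveau of rationally connected threefolds}, Geom. Topol. 26 (2022).
\bibitem{Ya} N.~Yagita, \emph{Coniveau filtrations and Milnor operations $Q_n$}, arXiv:2106.07061.
\end{thebibliography}

\end{document}
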